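\documentclass[12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\upi}{\underline{\pi}}
\newcommand{\Om}{\Omega^{\infty}_{\mathrm{o}}}
\newcommand{\Kgl}{\mathbf{K}_{gl}}
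\newcommand{\cell}{\mathrm{cell}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\trl}{\mathrm{tr}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Glo}{Glo}
\DeclareMathOperator{\Orb}{Orb}

\title{Symmetric products, Swan groups and the Whitehead conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an integral form of the Whitehead conjecture for all finite groups. It holds for every global cell structure on the K-theory spectrum of a symmetric monoidal groupoid with finite automorphism groups, for instance on the infinite symmetric product of the sphere spectrum. It follows that the higher equivariant K-groups of such a groupoid are given by a formula in its Swan groups and the stable homotopy of classifying spaces. We also show that the cellular homology of the layers of the symmetric product filtration is the integral homology of subgroup lattices. Combining the two results gives a new proof of Kuhn's theorem, with equivariant splittings for all finite $p$-groups.
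\end{abstract}
\maketitle

\section{Introduction}

The symmetric products of spheres assemble into spectra $Sp^n$, which filter the integral Eilenberg--MacLane spectrum:
\[ \bS=Sp^1\to Sp^2\to \dots \to Sp^{\infty}\simeq H\Z. \]
Localized at a prime $p$, the filtration only jumps at the powers of $p$, and every homotopy class of positive degree in $Sp^{p^k}$ dies in $Sp^{p^{k+1}}$. The last statement is the Whitehead conjecture, proved by Kuhn \cite{Kuh82}. It says that the homotopy groups of the layers form an exact complex, and its first case is the Kahn--Priddy theorem \cite{KP78}. Kuhn's proof and the later ones in \cite{KuP85, Beh11, Kuh15} rest on calculations in the mod $p$ homology of infinite loop spaces.

Evaluating on representation spheres makes $Sp^n$ a global spectrum \cite{Sch18}, with equivariant homotopy groups $\pi_*^G(Sp^n)$ for all finite groups $G$. Schwede \cite{Sch17} determined them in degree $0$. Hausmann \cite{Hau18} determined them rationally: they are the $G$-coinvariants of $H_*(L(G)_n,\Q)$, where $L(G)_n$ is the simplicial set of subgroup chains $H_0\leq\dots\leq H_k$ in $G$ with $[H_k:H_0]\leq n$. His answer shows that the Whitehead conjecture, read literally, fails equivariantly (Example \ref{ex:cyclic}). One would like to know what is true in its place.

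We show that the exactness in Kuhn's theorem is a property of the global spectrum $Sp^\infty$, and that it does not depend on the particular filtration. It holds integrally and for all finite groups. Moreover, it is shared by the algebraic K-theory of every category with finite automorphism groups.

To state this, let $\B\Gamma=\Sigma^\infty_+B_{gl}\Gamma$ be the suspension spectrum of the global classifying space of a finite group $\Gamma$. We call a global spectrum \emph{projective} if it is a retract of a sum of such spectra. A \emph{cell structure} on a connective global spectrum $E$ is a sequence $0=E_{-1}\to E_0\to E_1\to\dots$ with colimit $E$ for which all $P_k=\Sigma^{-k}(E_k/E_{k-1})$ are projective. Cell structures always exist. Next, a small symmetric monoidal groupoid $\cC$ has a global K-theory spectrum $\Kgl\cC$ \cite{Sch22, Len25}. Its group $\pi_0^G$ is the \emph{Swan group} $\Sw(G,\cC)$, the Grothendieck group of $G$-objects in $\cC$ under direct sum. The discrete monoid $\N$ gives $Sp^\infty$, finite sets give $\bS$, and the finitely generated projective modules over a ring give its algebraic K-theory. We write $[X,E]^G$ for the group of stable $G$-maps from a based $G$-space $X$ to $E$.

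\begin{Theorem}\label{thm:main}
Let $\cC$ be a small symmetric monoidal groupoid whose objects have finite automorphism groups, and choose any cell structure on $E=\Kgl\cC$. Then for every finite group $G$ and every finite based $G$-CW complex $X$ the sequence
\[ \dots\to [X,P_2]^G\to [X,P_1]^G\to [X,P_0]^G\to [X,E]^G\to 0 \]
is exact. Moreover, a class in $\pi_n^G(E_k)$ that vanishes in $E$ already vanishes in $E_{k+1}$.
\end{Theorem}

The conclusion is false for general connective spectra, and we characterize those for which it holds in Proposition \ref{prop:char}. Its strength is best seen in a form that does not mention cells. Let $\A$ be the global Burnside category, whose objects are the finite groups and whose morphisms are generated by homomorphisms and transfers.

\begin{Theorem}\label{thm:swan}
Let $\cC$, $G$ and $X$ be as in Theorem \ref{thm:main}.
\begin{enumerate}[(i)]
\item The composition map
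\[ \Sw(-,\cC)\otimes_{\A}[X,\B(-)]^G\to [X,\Kgl\cC]^G \]
is an isomorphism, and the corresponding higher $\Tor$ groups vanish.
\item Let $\Kgl\cC'\to\Kgl\cC$ be a morphism between two such spectra. If it is surjective on the Swan groups of all finite groups, then it is surjective on $[X,-]^G$. If it is bijective on them, then it is a global equivalence.
\end{enumerate}
\end{Theorem}

This has content even for the trivial group $G$. It presents the $n$-th K-group of $\cC$, for example of a finite ring, by biadditive symbols $[M,x]$ with $M\in\Sw(\Gamma,\cC)$ and $x\in\pi_n^s(B\Gamma_+)$. The only further relations are
\[ [\alpha^*M,x]=[M,\alpha_*x]\qquad\text{and}\qquad[\mathrm{ind}_H^\Gamma M,x]=[M,\tr_H^\Gamma x] \]
for homomorphisms $\alpha$ and subgroups $H\leq\Gamma$.

To apply Theorem \ref{thm:main} to the spectra $Sp^n$ we need to know how close they are to a cell structure, and this is decided by subgroup lattices. For any cell structure on $E$, the groups $\pi_0^G(P_k)$ form a chain complex. Its homology $H^\cell_*(E)(G)$ depends only on $E$, and rationally it agrees with $\pi_*^G(E)$. The first part of the next result is therefore an integral refinement of Hausmann's computation for the layers.

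\begin{Theorem}\label{thm:lattice}
For all finite groups $G$ and all $n\geq1$ there is an isomorphism
\[ H_*^\cell(Sp^n/Sp^{n-1})(G)\cong H_*(L(G)_n/G,\,L(G)_{n-1}/G;\,\Z). \]
After localization at $p$ and restriction to the family of $p$-groups, the spectra $Sp^{p^k}$ form a cell structure on $Sp^\infty$.
\end{Theorem}

\begin{Theorem}\label{thm:pgroups}
Let $G$ be a finite $p$-group. Put $P_0=\bS$ and $P_k=\Sigma^{-k}(Sp^{p^k}/Sp^{p^{k-1}})$ for $k\geq 1$, and put $Z_{-1}=Sp^\infty$ and $Z_k=\Sigma^{-k-1}(Sp^\infty/Sp^{p^k})$ for $k\geq0$.
\begin{enumerate}[(i)]
\item For every finite based $G$-CW complex $X$, the sequence
\[ \dots\to[X,P_2]^G\to[X,P_1]^G\to[X,\bS]^G\to\widetilde H^0(X/G;\Z)\to0 \]
is $p$-locally exact. The maps $\pi_n^G(Sp^{p^k})\to\pi_n^G(Sp^{p^{k+1}})$ are $p$-locally zero for $n>0$.
\item After $p$-completing the spectra, each fibration $\Omega^\infty Z_k\to\Omega^\infty P_k\to\Omega^\infty Z_{k-1}$ has a $G$-equivariant section, and hence splits as a product of $G$-spaces.
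\end{enumerate}
\end{Theorem}

The proof uses neither the Steenrod algebra, nor Dyer--Lashof operations, nor the Segal conjecture. So it is a new proof of Kuhn's theorem already for the trivial group. Its main ingredient is that the centralizers of finite subgroups in Hall's universal locally finite group are acyclic.

\begin{Remark}
That the layers $P_k$ are summands of classifying spaces is due to Mitchell--Priddy \cite{MP83} non-equivariantly. Sankar \cite{San} proved the analog for the mod $p$ symmetric powers over a fixed $p$-group. Our affine model in Section \ref{sec:affine} is inspired by the comparison of partition complexes with Tits buildings by Arone--Dwyer \cite{AD01}. Once Theorem \ref{thm:lattice} is known, Theorem \ref{thm:pgroups} can also be deduced from Kuhn's space level splitting and the Segal conjecture in the form of \cite{LMM82}. We do not reprove Kuhn's once delooped version, and we make no claims about compact Lie groups of positive dimension.
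\end{Remark}

\begin{Remark}
The use of symmetric groups and Burnside rings to prove the Kahn--Priddy theorem goes back to Segal \cite{Seg74}. Balderrama \cite{Bal26} recently gave an equivariant proof of that theorem using norms. Resolutions that split on infinite loop spaces are the framework of \cite{Kuh82, KuP85}, and cell structures in our sense are an instance of Bondarko's weight filtrations \cite{Bon10}. Trading spaces for groups by means of acyclic groups is an idea of Kan--Thurston \cite{KT76}. For the acyclicity of Hall's group itself see Berrick \cite{Ber89}.
\end{Remark}

The paper is organized as follows. Section \ref{sec:global} collects what we need about global spectra, orbispaces and cell structures. Theorems \ref{thm:main} and \ref{thm:swan} are proved in Section \ref{sec:proof}, and Theorems \ref{thm:lattice} and \ref{thm:pgroups} in Section \ref{sec:layers}. Section \ref{sec:examples} contains examples, among them a Kahn--Priddy theorem for the cokernel of $J$. In Section \ref{sec:properties} we characterize the spectra that satisfy Theorem \ref{thm:main}, and we identify the length filtration of the Steenrod algebra with an $\Ext$-grading.

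\section{Global homotopy and cell structures}\label{sec:global}

We work in one of two contexts:
\begin{enumerate}[(I)]
\item $\F$ is the family of all finite groups, and $R=\Z$;
\item $\F$ is the family of finite $p$-groups, and $R=\Z_{(p)}$.
\end{enumerate}
A global spectrum is an object of the stable $\infty$-category of $R$-local $\F$-global spectra. The restriction and localization functor from (I) to (II) is left out of the notation. Everything in this section and the next applies to both contexts. The letters $G,H,K$ denote groups in $\F$, while $\Gamma$ can be any finite group.

\subsection{Global spectra}
We use four standard facts. For the first three see \cite[Chapter 4]{Sch18} and \cite{Kor18, Sch20}. For the fourth see \cite{Sch22}, with saturated input, and \cite{Len25, Len22}.

\smallskip
\noindent\textbf{(G1)} Global spaces are presheaves of spaces on the $2$-category $\Glo$ with objects the groups in $\F$ and mapping groupoids $\Fun(BG,BK)$. The global classifying space $B_{gl}\Gamma$ is $G\mapsto\Fun(BG,B\Gamma)$. The suspension spectrum functor $\Sigma^\infty_+$ has a right adjoint $\Omega^\infty$, and $(\Omega^\infty E)(G)$ is the infinite loop space of the $G$-fixed point spectrum of $E$.

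\smallskip
\noindent\textbf{(G2)} The spectra $\B K$ with $K\in\F$ are connective compact generators, and $[\B K,E]=\pi_0^K(E)$. We define $\A$ as the full subcategory of the homotopy category spanned by them. A \emph{global functor} is a contravariant additive functor on $\A$. Global functors form the heart of a t-structure, so each global functor $N$ has an Eilenberg--MacLane spectrum $HN$. The $R$-module $\pi_0^G(\B\Gamma)$ is free on the classes $\tr_H^G(\alpha^*u)$. Here $u$ is the tautological class, and $(H\leq G,\ \alpha\colon H\to\Gamma)$ runs through representatives for conjugation by $G\times\Gamma$.

\smallskip
\noindent\textbf{(G3)} The geometric fixed point functors $\Phi^G$ are symmetric monoidal and jointly detect equivalences, and $\Phi^G(\Sigma^\infty_+Y)\simeq\Sigma^\infty_+Y(G)$. Hence $\Sigma^\infty_+$ inverts the maps that are homology isomorphisms at every $G$.

\smallskip
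\noindent\textbf{(G4)} For a small symmetric monoidal groupoid $\cC$, the global space $B_{gl}\cC\colon G\mapsto\Fun(BG,\cC)$ is an $E_\infty$-monoid. The spectrum $\Kgl\cC$ is connective. In context (I) there is a monoid map $B_{gl}\cC\to\Omega^\infty\Kgl\cC$ which is a group completion at every $G$. If $\cC$ consists of the finite free $\Gamma$-sets, then $\Kgl\cC\simeq\B\Gamma$; this is the global Barratt--Priddy--Quillen theorem.

\smallskip
The spectrum $Sp^\infty$ is the Eilenberg--MacLane spectrum of the constant global functor $\underline R$ \cite{dS03}. It agrees with $\Kgl\N$.

We call a global spectrum \emph{projective} if it is a retract of a sum of spectra $\B K$ with $K\in\F$. A map out of a projective spectrum lifts along every morphism that is surjective on the global functor $\upi_0$.

\begin{Lemma}\label{lem:sylow}
For every finite group $\Gamma$, the spectrum $\B\Gamma$ is compact and projective.
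\end{Lemma}
\begin{proof}
Only context (II) needs an argument. Let $S$ be a Sylow $p$-subgroup of $\Gamma$, and let $a=[\Gamma/S]\in\pi_0^\Gamma(\bS)$. In context (I), the class $a\cdot u=\tr_S^\Gamma\res_S^\Gamma u$ defines a self-map $f$ of $\B\Gamma$ that factors through $\B S$. This map is the diagonal $\B\Gamma\to\B\Gamma\wedge\B\Gamma$ followed by $a\wedge\mathrm{id}$. So on the homology of the component of $\alpha\colon G\to\Gamma$ in $(B_{gl}\Gamma)(G)$, the map $\Phi^Gf$ is multiplication by $|(\Gamma/S)^{\alpha(G)}|$. If $G$ is a $p$-group, this number is prime to $p$. Hence $f$ becomes an equivalence in context (II), and there $\B\Gamma$ is a retract of $\B S$.
\end{proof}

\subsection{Orbispaces}
Let $i\colon\Orb\to\Glo$ be the subcategory of injective homomorphisms. An \emph{orbispace} is a presheaf of spaces on $\Orb$. We write $y(\Gamma)\subset i^*B_{gl}\Gamma$ for the orbispace that sends $G$ to the groupoid of faithful functors $BG\to B\Gamma$. The left adjoint $i_!$ of $i^*$ satisfies
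\begin{equation}\label{eq:kan} (i_!Y)(G)\simeq\coprod_{N\trianglelefteq G}Y(G/N). \end{equation}
Indeed, both sides preserve colimits in $Y$, and the natural map from right to left is an equivalence for representable $Y$. We put
\[ \bS[Y]=\Sigma^\infty_+i_!Y\qquad\text{and}\qquad\Om E=i^*\Omega^\infty E. \]
These functors are adjoint, and both preserve filtered colimits. By \eqref{eq:kan} we have $\bS[y(\Gamma)]\simeq\B\Gamma$. By \eqref{eq:kan} and (G3), the functor $\bS[-]$ inverts levelwise homology isomorphisms.

For a based orbispace $Y$, let $\widetilde\bS[Y]$ be the cofiber of $\bS[*]\to\bS[Y]$. Then $\bS[Y]\simeq\bS[*]\oplus\widetilde\bS[Y]$. Note that $\bS[*]$ is not the sphere spectrum. We write $E^0(Y)=[\widetilde\bS[Y],E]$, which is the set of based homotopy classes of maps $Y\to\Om E$.

A based orbispace is \emph{finite} if it is built from the $y(K)_+$ by finite colimits. In that case $\widetilde\bS[Y]$ is compact. Every based orbispace is a filtered colimit of finite ones. The colimit preserving functor with $G/H_+\mapsto y(H)_+$ takes a finite based $G$-CW complex $X$ to a finite based orbispace $X/\!\!/G$, and
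\[ E^0(X/\!\!/G)=[X,E]^G. \]

\subsection{Cell structures}
Cell structures are defined as in the introduction. One obtains a cell structure on any connective spectrum by successively choosing maps from projective spectra that are surjective on $\upi_0$.

The \emph{cellular complex} of a cell structure on $E$ is the complex $C=\upi_0(P_\bullet)$ of projective global functors. Filtering by the $E_k$ gives
\begin{equation}\label{eq:bredon} [E,\Sigma^sHN]\cong H^s(\Hom(C,N)) \end{equation}
for every global functor $N$. Taking $N$ injective shows that the homology $H^\cell_*(E)$ of $C$ does not depend on the cell structure. Rationally it agrees with $\upi_*(E)$, because the higher homotopy groups of the $\B K$ are finite.

For a global functor $N$, let $\tau N(H)$ be the quotient of $N(H)$ by the transfers from proper subgroups. This is a right exact functor of $N$. By (G2), $\tau\upi_0(\B\Gamma)(H)$ is free on the conjugacy classes of homomorphisms $H\to\Gamma$.

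\begin{Lemma}\label{lem:hurewicz}
Let $E$ have a cell structure with cellular complex $C$.
\begin{enumerate}[(i)]
\item If $\tau C(H)$ is exact in degrees $<k$ for all $H\in\F$, then $E$ is $k$-connective.
\item If in addition $P_j=0$ for $j>k$, then $\Sigma^{-k}E$ is projective.
\item A map of cell structures that induces quasi-isomorphisms on all the complexes $\tau C(H)$ induces an equivalence on colimits.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) Suppose that $H_r(C)$ is the lowest non-zero homology. Then $C$ is homotopy equivalent to a complex starting in degree $r$, so $H_r(\tau C)=\tau H_r(C)$. This is non-zero at any group of minimal order on which $H_r(C)$ is non-zero. Hence $C$ is exact in degrees $<k$. Now let $E$ be $r$-connective with $r<k$, and put $N=\upi_r(E)$. Then $\Hom(N,N)=[E,\Sigma^rHN]$ vanishes by \eqref{eq:bredon}, so $N=0$.

(ii) Choose a map $P\to\Sigma^{-k}E$ with projective source that is surjective on $\upi_0$. Its cofiber is $1$-connective, whereas $\Sigma^{-k}E$ is built from spectra $\Sigma^jP'$ with $j\leq0$ and $P'$ projective. So the map to the cofiber is null, and $\Sigma^{-k}E$ is a retract of $P$.

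(iii) The cofiber has a cell structure whose cellular complex is the mapping cone. Apply (i) for all $k$.
\end{proof}

\section{Proof of exactness}\label{sec:proof}

\subsection{Geometric idea}
By the Barratt--Priddy--Quillen theorem, every element of $\pi_n(\bS)$ with $n>0$ lies in the image of a stable map $B\Gamma_+\to\bS$ given by a virtual $\Gamma$-set. To lift it along a morphism of global spectra it therefore suffices to lift that virtual $\Gamma$-set, which is a question about $\upi_0$. To repeat this step along a cell structure, we need a form of the statement that passes to fibers.

\begin{Def}
A global spectrum is \emph{flat} if every map to it from a compact global spectrum factors through a projective one. A connective global spectrum $E$ is \emph{$\Omega$-flat} if $\bS[\Om E]$ is flat.
\end{Def}

Both classes are closed under retracts and filtered colimits. In the definition of flatness one can take the projective spectrum to be a finite sum of spectra $\B K$, hence compact.

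For a fixed group, the group completion of $B_{gl}\cC$ can be modeled by a mapping telescope. The difficulty is that no single telescope works for all groups. We get around this by working over the classifying space of a group that contains all finite groups and is invisible to homology.

\subsection{Hall's group}
Let $U_1$ be the trivial group, and let $U_{j+1}$ be the symmetric group of the set $U_j\times\{1,\dots,(j+1)!\}$. We embed $U_j$ into $U_{j+1}$ by left translation on the first factor. The union $U$ is a model for Hall's universal locally finite group \cite{Hal59}. Put $y(U)=\colim_jy(U_j)$.

\begin{Lemma}\label{lem:diagonal}
Let $D$ be a finite group, $\ell$ a prime and $t\geq1$. Suppose that $m$ is divisible by a power of $\ell$ greater than $t$. Then the diagonal $D\to D^m\to D^m\rtimes\Sigma_m$ induces the zero map on $H^t(-;\bF_\ell)$.
\end{Lemma}
\begin{proof}
The restriction $x$ of a class to $D^m$ is $\Sigma_m$-invariant. By the K\"unneth theorem we can write $x=\sum_Ix_I$, where $x_I$ has positive degree exactly in the factors indexed by $I\subseteq\{1,\dots,m\}$. Only sets with $1\leq|I|\leq t$ occur, and $\Sigma_m$ permutes the $x_I$. The diagonal $\Delta\colon D\to D^m$ is $\Sigma_m$-invariant, so
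\[ \Delta^*x=\sum_{s=1}^t\binom ms\,\Delta^*x_{\{1,\dots,s\}}. \]
Each coefficient $\binom ms=\frac ms\binom{m-1}{s-1}$ is divisible by $\ell$.
\end{proof}

\begin{Prop}\label{prop:hall}
For every $G$, the space $y(U)(G)$ has the integral homology of a point.
\end{Prop}
\begin{proof}
The group $G$ embeds into some $U_j$. Two embeddings into $U_j$ become conjugate in $U_{j+1}$, because they define free $G$-sets of the same size. So $y(U)(G)$ is the classifying space of the centralizer $C=\bigcup_jC_j$ of one embedded copy of $G$, where $C_j$ is its centralizer in $U_j$.

Let $D$ be the group of bijections of the set $U_j$ that commute with left translation by $G$, and let $m=(j+1)!$. The inclusion $C_j\to C_{j+1}$ factors as
\[ C_j\to D\xrightarrow{\ \Delta\ }D^m\rtimes\Sigma_m\to C_{j+1}. \]
Fix a prime $\ell$ and $t\geq1$. By Lemma \ref{lem:diagonal}, this map is zero on $H_t(-;\bF_\ell)$ for all large $j$. Thus $C$ is $\bF_\ell$-acyclic for every $\ell$. It is rationally acyclic because it is locally finite, and so it is acyclic.
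\end{proof}

\subsection{Flatness of K-theory}

\begin{Prop}\label{prop:kflat}
If the objects of $\cC$ have finite automorphism groups, then $\Kgl\cC$ is $\Omega$-flat. Projective spectra are $\Omega$-flat.
\end{Prop}
\begin{proof}
Let $f\colon B_{gl}\cC\to\mathcal X$ be the levelwise group completion, and put $M=i^*B_{gl}\cC$ and $X=i^*\mathcal X$. By (G4), the orbispace $\Om\Kgl\cC$ is $X$ in context (I), and it is a sequential colimit of copies of $X$ in context (II). So it suffices to show that $\bS[X]$ is flat. Group completion commutes with filtered colimits, so we may assume that $\cC$ has countably many isomorphism classes.

Let $\varphi\colon Q\to\bS[X]$ be a map with compact source. By Proposition \ref{prop:hall}, the projection
\[ \colim_j\bS[y(U_j)\times X]=\bS[y(U)\times X]\to\bS[X] \]
is an equivalence. Hence $\varphi$ factors through the projection $\bS[y(\Gamma)\times X]\to\bS[X]$ for some $\Gamma=U_j$.

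Choose a sequence $\rho_1,\rho_2,\dots$ of $\Gamma$-objects in $\cC$ in which every isomorphism class occurs infinitely often. Each $\rho_r$ defines a map $y(\Gamma)\to M$, $\alpha\mapsto\alpha^*\rho_r$, and thus a self-map
\[ (\alpha,c)\mapsto(\alpha,\,c\oplus\alpha^*\rho_r) \]
of $y(\Gamma)\times M$. Let $T$ be the telescope of these self-maps. The corresponding self-maps of $y(\Gamma)\times X$ are equivalences, so $f$ induces a map $T\to y(\Gamma)\times X$ over $y(\Gamma)$.

We claim that this map is a levelwise homology isomorphism. It suffices to check this on the fiber over an embedding $\alpha\colon G\to\Gamma$. There the source is the telescope of $M(G)$ along the objects $\alpha^*\rho_r$. Every $G$-object is a direct summand of the restriction of its induction to $\Gamma$. So the homology of this telescope is $H_*(M(G))[\pi_0^{-1}]$, which is $H_*(X(G))$ by the group completion theorem \cite{MS76}. This proves the claim.

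It follows that $\varphi$ factors through a finite stage of $\bS[T]$. That is, it factors through $\bS[g]$ for a map of the form
\[ g\colon y(\Gamma)\times M\to X,\qquad(\alpha,c)\mapsto f(c)-f(\alpha^*\sigma), \]
where $\sigma=\rho_1\oplus\dots\oplus\rho_r$. The same formula makes sense for non-injective $\alpha$, and it defines a map of global spaces
\[ \coprod_{[c]}B_{gl}(\Gamma\times\Aut(c))=B_{gl}\Gamma\times B_{gl}\cC\to\mathcal X. \]
A homomorphism to $\Gamma\times\Aut(c)$ is injective as soon as its first component is. Therefore $g$ factors as
\[ y(\Gamma)\times M\subset\coprod_{[c]}y(\Gamma\times\Aut(c))\to X. \]
So $\varphi$ factors through $\bigoplus_{[c]}\B(\Gamma\times\Aut(c))$. The groups $\Aut(c)$ are finite, so this spectrum is projective by Lemma \ref{lem:sylow}.

For the second statement, a finite sum of spectra $\B K$ is the K-theory of a product of groupoids of finite free $K$-sets, by (G4). Every projective spectrum is a retract of a filtered colimit of such sums.
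\end{proof}

\subsection{Passing to fibers}

\begin{Lemma}\label{lem:lift}
Let $E$ be $\Omega$-flat, and let $E'\to E$ be surjective on $\upi_0$. Then $E'^{\,0}(Y)\to E^0(Y)$ is surjective for every finite based orbispace $Y$.
\end{Lemma}
\begin{proof}
A map $\widetilde\bS[Y]\to E$ factors through the counit $\widetilde\bS[\Om E]\to E$. The source of the counit is a retract of $\bS[\Om E]$, and so it is flat. Since $\widetilde\bS[Y]$ is compact, our map factors through a projective spectrum. The map from that spectrum to $E$ lifts to $E'$.
\end{proof}

\begin{Prop}\label{prop:fiber}
Let $E'\to E$ be a morphism of $\Omega$-flat spectra that is surjective on $\upi_0$. Then its fiber $F$ is $\Omega$-flat.
\end{Prop}
\begin{proof}
The fiber is connective. The orbispace $\Om E'$ is the fiber of the boundary map $\delta\colon\Om E\to\Om\Sigma F$. Write $\Om E$ as a filtered colimit of finite based orbispaces $Y_j$, and let $T_j$ be the fiber of the restriction of $\delta$ to $Y_j$. Then $\Om E'\simeq\colim_jT_j$, compatibly with the inclusions of $\Om F$ as the fiber over the basepoint. By Lemma \ref{lem:lift}, the restriction of $\delta$ to $Y_j$ is based null-homotopic. So $T_j\simeq Y_j\times\Om F$, and the inclusion $\Om F\to T_j$ has a retraction $r_j$.

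Now let $\varphi\colon Q\to\bS[\Om F]$ be a map with compact source. Its composite to $\bS[\Om E']$ factors through a compact projective spectrum $P$. As $P$ and $Q$ are both compact, for large $j$ the composite $Q\to\bS[\Om F]\to\bS[T_j]$ already factors through $P$. Composing with $\bS[r_j]$ shows that $\varphi$ factors through $P$.
\end{proof}

\subsection{Exactness}
Given a cell structure on $E$, put $Z_k=\Sigma^{-k-1}(E/E_k)$ for $k\geq-1$. These spectra are connective, $Z_{-1}=E$, and there are cofiber sequences
\begin{equation}\label{eq:cofiber} Z_k\to P_k\to Z_{k-1}. \end{equation}
The differential $P_{k+1}\to P_k$ is the composite through $Z_k$.

\begin{Theorem}\label{thm:exact}
Let $E$ be an $\Omega$-flat spectrum with a cell structure. Then all $Z_k$ are $\Omega$-flat, and for every finite based orbispace $Y$ the sequences
\[ 0\to Z_k^0(Y)\to P_k^0(Y)\to Z_{k-1}^0(Y)\to0 \]
are exact.
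\end{Theorem}
\begin{proof}
The map $P_k\to Z_{k-1}$ is surjective on $\upi_0$ because $Z_k$ is connective. Its source is $\Omega$-flat by Proposition \ref{prop:kflat}. So Proposition \ref{prop:fiber} shows inductively that all $Z_k$ are $\Omega$-flat. Surjectivity on the right follows from Lemma \ref{lem:lift}. Injectivity on the left follows from surjectivity for $\Sigma Y$.
\end{proof}

We prove the first two theorems of the introduction for every $\Omega$-flat spectrum $E$, in either context. By Proposition \ref{prop:kflat} this covers $\Kgl\cC$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Splicing the sequences of Theorem \ref{thm:exact} for $Y=X/\!\!/G$ gives the long exact sequence. Next, a class in $\pi_n^G(E_k)$ that vanishes in $E$ comes from $\pi_{n+1}^G(E/E_k)=\pi_{n-k}^G(Z_k)$. This group is zero if $n<k$. Otherwise it is a quotient of $\pi_{n-k}^G(P_{k+1})=\pi_{n+1}^G(E_{k+1}/E_k)$, by Theorem \ref{thm:exact}. In both cases the class vanishes in $E_{k+1}$.
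\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:swan}]
Choose a cell structure on $E$. Theorem \ref{thm:main} for $X=S^0$ and all groups says that $\upi_0(P_\bullet)$ is a projective resolution of $\upi_0(E)$. Let $h$ be the covariant functor $\B K\mapsto[X,\B K]^G$ on $\A$. The composition map $\upi_0(P)\otimes_\A h\to[X,P]^G$ is an isomorphism for $P=\B K$. Since $X$ is finite, it is then an isomorphism for all projective $P$. So the complex $[X,P_\bullet]^G$ computes $\Tor_*^\A(\upi_0(E),h)$, and (i) follows from Theorem \ref{thm:main}. Part (ii) follows from (i), which is natural in $E$, and from the right exactness of the tensor product.
\end{proof}

\section{The layers of the symmetric product filtration}\label{sec:layers}

\subsection{Trees}\label{sec:trees}
Let $\nu_n$ be the reduced natural representation of $\Sigma_n$. The identification
\[ Sp^n(S^V)/Sp^{n-1}(S^V)\cong S^V\wedge(S^{\nu_n\otimes V}/\Sigma_n) \]
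shows that $Sp^n/Sp^{n-1}$ is the cofiber of $\Sigma^\infty_+(S(\nu_n\otimes-)/\Sigma_n)\to\bS$, where $S(\nu_n\otimes-)$ is the orthogonal space of unit spheres. This is Schwede's description of the layers \cite[Section 1]{Sch17}; see also \cite[Section 3.6]{Hau18}. We replace it by a model with visible cells.

Consider the poset of partitions $\lambda$ of $\{1,\dots,n\}$ with at least two blocks, where $\lambda\leq\mu$ if $\lambda$ refines $\mu$. Let $\R^\lambda\subseteq\R^n$ be the subspace of functions that are constant on the blocks of $\lambda$. Writing $\mathbf L$ for spaces of linear isometric embeddings, we define an orthogonal space with $\Sigma_n$-action by
\[ \mathcal E_n(V)=\hocolim_\lambda\mathbf L(\R^\lambda,V). \]
The maps in the diagram are given by restriction to subspaces.

Let $\U_G$ be a complete $G$-universe, and let $\Theta\leq\Sigma_n\times G$ be a subgroup. Put $\Theta_0=\Theta\cap\Sigma_n$. For a $\Theta$-invariant partition $\lambda$, the space $\mathbf L(\R^\lambda,\U_G)^\Theta$ is contractible if every $\Theta_0$-orbit lies in a block of $\lambda$, and it is empty otherwise. If $\Theta_0$ is not transitive, its orbits form the smallest such partition, so $\mathcal E_n(\U_G)^\Theta$ is contractible. If $\Theta_0$ is transitive, this space is empty. The same holds for $S(\nu_n\otimes\U_G)^\Theta$. So both projections from $\mathcal E_n(\U_G)\times S(\nu_n\otimes\U_G)$ are $(\Sigma_n\times G)$-homotopy equivalences. Passing to $\Sigma_n$-orbits gives a global equivalence
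\begin{equation}\label{eq:layer} Sp^n/Sp^{n-1}\simeq\mathrm{cofiber}\bigl(\Sigma^\infty_+(\mathcal E_n/\Sigma_n)\to\bS\bigr). \end{equation}

A \emph{tree} of height $j\geq0$ and weight $n$ is a sequence $S_0\to\dots\to S_j=*$ of non-bijective surjections of finite sets, with a weight function $w\colon S_0\to\{1,2,\dots\}$ of total sum $n$. For $j\geq1$, the isomorphism classes of trees correspond to the $\Sigma_n$-orbits of chains $\lambda_0<\dots<\lambda_{j-1}$. Here $S_r$ is the set of blocks of $\lambda_r$, and $w$ records the block sizes of $\lambda_0$. The image of the stabilizer of the chain in $O(\R^{\lambda_0})$ is the automorphism group $\Gamma$ of the tree, and $\mathbf L(\R^{\lambda_0},-)/\Gamma$ is a model for $B_{gl}\Gamma$.

The skeleta of the homotopy colimit thus give a finite cell structure on \eqref{eq:layer}. In dimension $j$ it has one cell $\B\Gamma$ for each isomorphism class of trees of height $j$ and weight $n$. The face $d_r$ omits $S_r$, and $d_0$ also sums the weights over the fibers of $S_0\to S_1$.

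For a finite group $H$, let $T_n(H)$ be the complex of free abelian groups whose basis in degree $j$ is the set of isomorphism classes of trees with $H$-action, of height $j$ and weight $n$. Its differential is $\sum_{r=0}^{j-1}(-1)^rd_r$. By (G2), the cellular complex $C$ of \eqref{eq:layer} satisfies
\begin{equation}\label{eq:trees} C(G)\cong R\otimes\Bigl(\bigoplus_{H\leq G}T_n(H)\Bigr)_G\qquad\text{and}\qquad\tau C(H)\cong R\otimes T_n(H). \end{equation}

\subsection{Comparison with the subgroup lattice}
Let $\Lambda_n(H)$ be the complex whose basis in degree $j$ is the set of $H$-conjugacy classes of chains $H_0<\dots<H_j=H$ with $[H:H_0]=n$. Its differential is $\sum_{r=1}^{j-1}(-1)^rd_r$. The $H$-trees for which $S_0$ is transitive and $w=1$ correspond to such chains, via $S_r=H/H_r$. The remaining $H$-trees span a subcomplex, which contains the image of $d_0$. We obtain a surjective chain map
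\[ \kappa\colon T_n(H)\to\Lambda_n(H). \]

\begin{Prop}\label{prop:kappa}
For every finite group $G$, the map $\kappa\colon T_n(G)\to\Lambda_n(G)$ is a homotopy equivalence of complexes of $\Z[\Aut(G)]$-modules.
\end{Prop}
\begin{proof}
In this proof `contractible' and `homotopy equivalence' refer to complexes, or equivalently simplicial objects, of $\Z[\Aut(G)]$-modules. All filtrations and short exact sequences that occur come from invariant subsets of a basis. They are therefore degreewise split, and contractibility has the two-out-of-three property for them.

\emph{Step 1: Forests.} A \emph{forest} of height $j$ is a sequence $S_0\to\dots\to S_j$ of surjections of finite $G$-sets, with an invariant weight function on $S_0$. We now allow bijections and empty sets, and $S_j$ is arbitrary. The isomorphism classes of forests form a simplicial commutative monoid $F$ under disjoint union. It is graded by total weight, which we indicate by a superscript. Each $F_j$ is freely generated by the forests with $S_j$ transitive. For $n\geq1$, appending a point at the end of a forest is an extra degeneracy of $F^{(n)}$. So the augmentation $\Z[F^{(n)}]\to\Z$ is a homotopy equivalence.

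Let $I$ be the ideal of positive weight in the simplicial polynomial ring $\Z[F]$, and put $X=I/I^2$. Then $I^r/I^{r+1}=\Sym^r(X)$, and $X^{(1)}$ is the constant object $\Z$.

We claim that $X^{(n)}$ is contractible for $n>1$, and argue by induction. For $2\leq r<n$, the object $\Sym^r(X)^{(n)}$ is a sum of tensor products, each of which has a factor $\Sym^a(X^{(m)})$ with $a\geq1$ and $1<m<n$. Levelwise functors preserve simplicial homotopies, so these summands are contractible. It follows that $\Z=(I^n)^{(n)}\to(I^2)^{(n)}$ is a homotopy equivalence. The inclusion $(I^n)^{(n)}\to\Z[F^{(n)}]$ is one as well, being a section of the augmentation. Hence $X^{(n)}=\Z[F^{(n)}]/(I^2)^{(n)}$ is contractible.

\emph{Step 2: Chains.} Let $n>1$. The normalized complex $NX^{(n)}$ has as a basis the forests of weight $n$ without bijections and with $S_j$ transitive. Discard those for which $S_0$ is not transitive or $w\neq1$. This gives a surjection onto a complex $J$ with basis the $G$-conjugacy classes of chains $H_0<\dots<H_j\leq G$ with $[G:H_0]=n$, and with differential $\sum_{r=1}^j(-1)^rd_r$. The complex $J$ is contractible. A contraction sends a chain to $(-1)^{j+1}(H_0<\dots<H_j<G)$ if $H_j\neq G$, and to zero otherwise. So the kernel of $NX^{(n)}\to J$ is contractible.

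\emph{Step 3: Induction.} We show by induction on $n$, for all groups at once, that the kernel $\mathcal K_n(G)$ of $\kappa$ is contractible. It is zero for $n=1$. For $n>1$, filter $NX^{(n)}$ and $J$ by $d=|S_j|=[G:H_j]$, which is a divisor of $n$. The last face increases $d$, and the other faces preserve it. A forest with $S_j=G/H$ is determined by its fiber over the base coset, which is an $H$-tree of weight $n/d$. So the graded pieces of the kernel of $NX^{(n)}\to J$ are
\[ \Bigl(\bigoplus_{[G:H]=d}\mathcal K_{n/d}(H)\Bigr)_G. \]
Let $d>1$. By induction each summand is contractible over $\Z[\Aut(H)]$. So the sum is contractible over $\Z[\Aut(G)]$, and so are its coinvariants. By Step 2, the remaining piece $\mathcal K_n(G)$, for $d=1$, is contractible too.
\end{proof}

The normalized chain complex of the pair $(L(G)_n/G,L(G)_{n-1}/G)$ is $(\bigoplus_{H\leq G}\Lambda_n(H))_G$. So \eqref{eq:trees} and Proposition \ref{prop:kappa} prove the first statement of Theorem \ref{thm:lattice}.

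\subsection{An affine model}\label{sec:affine}
For the rest of this section we work in context (II). If $n$ is not a power of $p$, then $\Lambda_n(H)=0$ for all $p$-groups $H$. By Proposition \ref{prop:kappa} and Lemma \ref{lem:hurewicz}(i), the layer $Sp^n/Sp^{n-1}$ is then trivial.

Let $n=p^k$ with $k\geq1$, and identify $\{1,\dots,n\}$ with $V=\bF_p^k$. Let $\mathcal E^\aff\subseteq\mathcal E_n$ be the homotopy colimit over the partitions of $V$ into the cosets of a subspace $W\neq V$. It is invariant under the affine group $\Aff(V)$. Define $D_k$ as the cofiber of $\Sigma^\infty_+(\mathcal E^\aff/\Aff(V))\to\bS$. It comes with a cellular map
\[ D_k\to Sp^n/Sp^{n-1}. \]
The $j$-cells of $D_k$ correspond to the orbits of flags $W_0<\dots<W_j=V$. The group attached to a flag is the automorphism group of the sequence of affine spaces $V/W_0\to\dots\to V/W_j$. In particular $D_k$ has no cells above dimension $k$.

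As before, applying $\tau$ to the cellular complex of $D_k$ gives $R\otimes T^\aff(H)$. Here $T^\aff(H)$ has as a basis the isomorphism classes of sequences $S_0\to\dots\to S_j=*$ of affine $\bF_p$-spaces with affine $H$-action, where $\dim S_0\leq k$ and the maps are equivariant affine non-bijective surjections. The map $T^\aff(H)\to T_n(H)$ forgets the affine structure and puts the constant weight $n/|S_0|$ on $S_0$.

\begin{Prop}\label{prop:affine}
For every $p$-group $H$, the composite $T^\aff(H)\to T_n(H)\to\Lambda_n(H)$ is a quasi-isomorphism, and the homology of these complexes is concentrated in degree $k$.
\end{Prop}
\begin{proof}
Let $T^\trl\subseteq T^\aff(H)$ be spanned by the sequences in which $H$ acts on $S_0$ by translations. Let $\Lambda^\trl\subseteq\Lambda_n(H)$ be spanned by the chains in which $H_0$ contains the Frattini subgroup $\mathrm{Fr}(H)$. Both are subcomplexes, and the composite maps $T^\trl$ to $\Lambda^\trl$. We use the conical contractions of Quillen \cite{Qui78}. When such a contraction commutes with a group action, it gives an equivariant contraction of the augmented chain complex, and hence a contraction of the coinvariants.

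\emph{Step 1: $T^\aff(H)/T^\trl$ is acyclic.} Filter by $\dim S_0$. Up to shift and sign, the graded pieces are sums of $\Aut_H(S_0)$-coinvariants of augmented chain complexes. The poset in question consists of the proper non-zero $H$-invariant subspaces $W$ of the translation space $V_0$ of $S_0$. The linear action on $V_0$ is non-trivial, and $H$ is a $p$-group. So $V_0^H\neq V_0$ and $W^H\neq0$, and the poset is contracted by $W\geq W^H\leq V_0^H$.

\emph{Step 2: $\Lambda_n(H)/\Lambda^\trl$ is acyclic.} This complex is a sum over the conjugacy classes of subgroups $H_0$ of index $n$ that do not contain $\mathrm{Fr}(H)$. Up to shift and sign, each summand is the complex of $N_H(H_0)$-coinvariants of the augmented chains on the poset of subgroups $K$ with $H_0<K<H$. That poset is contracted by $K\leq K\cdot\mathrm{Fr}(H)\geq H_0\cdot\mathrm{Fr}(H)$.

\emph{Step 3: $T^\trl\to\Lambda^\trl$ is a quasi-isomorphism.} A basis element of $T^\trl$ is an isomorphism class of diagrams $H\to V_0\to\dots\to V_j=0$, where the first map is a homomorphism and the others are non-bijective linear surjections. Let $K_r$ be the kernel of $H\to V_r$, and let $c_r$ be the dimension of its cokernel.

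These data determine the isomorphism class. Indeed, the images $H/K_r$ form a subdiagram of surjections. Such a diagram is an injective representation of the linear quiver, so it splits off. The complement is again a diagram of surjections, and is determined by its dimensions $c_r$.

So the basis consists of the chains ending in $(H,0)$ in the poset
\[ \cQ=\{(K,c)\mid\mathrm{Fr}(H)\leq K\leq H,\ c\geq0,\ \log_p[H:K]+c\leq k\}, \]
where $(K,c)\leq(K',c')$ means that $K\leq K'$ and $c\geq c'$. The map to $\Lambda^\trl$ is surjective. It retains exactly the chains that start at one of the minimal elements $(K,0)$ with $[H:K]=p^k$. Let $\cQ'$ be obtained from $\cQ$ by removing these elements and $(H,0)$. Then the kernel is a shift of the augmented chain complex of $\cQ'$. This poset is contracted by
\[ (K,c)\geq(K,\max(c,1))\leq(H,1). \]

Finally, $\Lambda^\trl$ is a sum of double shifts of augmented chain complexes of Tits buildings, one for each quotient $H/H_0\cong\bF_p^k$. By the Solomon--Tits theorem its homology is concentrated in degree $k$.
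\end{proof}

By Propositions \ref{prop:kappa} and \ref{prop:affine} and Lemma \ref{lem:hurewicz}(iii), the map $D_k\to Sp^n/Sp^{n-1}$ is an equivalence. By Lemma \ref{lem:hurewicz}(ii), the spectrum $\Sigma^{-k}D_k$ is projective. The layers between consecutive powers of $p$ are trivial, so $\Sigma^{-k}(Sp^{p^k}/Sp^{p^{k-1}})\simeq\Sigma^{-k}D_k$ is compact and projective. This completes the proof of Theorem \ref{thm:lattice}.

\subsection{Equivariant splittings}
\begin{proof}[Proof of Theorem \ref{thm:pgroups}]
The spectrum $Sp^\infty\simeq\Kgl\N$ is $\Omega$-flat, and in context (II) the $Sp^{p^k}$ form a cell structure on it. We have $[X,Sp^\infty]^G=\widetilde H^0(X/G;R)$. So (i) is a case of Theorem \ref{thm:main}, which we proved in both contexts.

For (ii), note that $P_k$ is a retract of a finite sum of spectra $\B K$. Its equivariant homotopy groups are thus finitely generated over $\Z_{(p)}$, by the tom Dieck splitting. By \eqref{eq:cofiber} the same holds for the $Z_k$. So for finite $X$, completing these spectra has the effect of tensoring $[X,-]^G$ with $\Z_p$. By Theorem \ref{thm:exact}, the boundary map
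\[ \delta\colon\Omega^\infty(Z_{k-1})^\wedge_p\to\Omega^\infty\Sigma(Z_k)^\wedge_p \]
is null when restricted to any finite based $G$-CW complex.

Write the source of $\delta$ as a filtered colimit of such complexes $X_j$. The homotopy groups of the spectra of $G$-maps from $X_j$ to $\Sigma(Z_k)^\wedge_p$ are finitely generated $\Z_p$-modules. Cofiltered systems of such modules have no higher derived limits \cite{Jen72}. So a $G$-map from the colimit is determined up to homotopy by its restrictions to the $X_j$. Hence $\delta$ is null, and the fibration splits.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{Example}[The Kahn--Priddy theorem for $p$-groups]
Work in context (II). The fiber $Z_0$ of $\bS\to Sp^\infty$ is $\Omega$-flat, and $\pi_0^G(Z_0)$ is the augmentation ideal of the $p$-local Burnside ring. Let $t\in\pi_0^{C_p}(Z_0)$ be the class of the free orbit minus $p$. If $H$ is normal of index $p$ in $K\leq G$, then $[G/H]-p[G/K]$ is the transfer of an inflation of $t$. Every subgroup of a $p$-group is joined to the whole group by a chain of such inclusions. So $t\colon\B C_p\to Z_0$ is surjective on $\upi_0$. Lemma \ref{lem:lift} for $X=S^V$ now shows that
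\[ t_*\colon\pi_V^G(\B C_p)\to\pi_V^G(\bS) \]
is $p$-locally surjective for every $p$-group $G$ and every non-zero representation $V$, including those with $V^G=0$.
\end{Example}

\begin{Example}[Cyclic groups of order $qr$]\label{ex:cyclic}
Theorem \ref{thm:pgroups} does not extend to all finite groups. Take primes $p^2<q<r$, and let $G=C_{qr}$. For $r\leq n<qr$, the complex $L(G)_n$ is the same circle. If $k$ is minimal with $p^k\geq r$, then $p^{k+1}<p^2r<qr$. By \cite{Hau18}, the map
\[ \pi_1^G(Sp^{p^k})\otimes\Q\to\pi_1^G(Sp^{p^{k+1}})\otimes\Q \]
is then an isomorphism of one-dimensional vector spaces. This is consistent with Theorem \ref{thm:main}. By Theorem \ref{thm:lattice}, the class is created by a $1$-cell of the $r$-th layer and killed by a $2$-cell of the $qr$-th layer.
\end{Example}

\begin{Example}[The cokernel of $J$]
Let $p$ be odd, and let $q$ be a prime that generates $(\Z/p^2)^\times$. Work in context (II), and let $j$ be the global K-theory of $\bF_q$. Its underlying spectrum is the connective image of $J$ spectrum \cite{Qui72}.

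The Brauer character of an $\bF_q$-representation of a $p$-group is invariant under the $q$-th Adams operation, and is therefore rational valued. By theorems of Roquette, Ritter and Segal \cite{Roq58, Rit72, Seg72}, it is a virtual permutation character. So the unit $\bS\to j$ is surjective on $\upi_0$. By Lemma \ref{lem:lift} it is surjective on $[X,-]^G$ for every $p$-group $G$ and finite $X$. By Proposition \ref{prop:fiber} its fiber $c$, a global form of the cokernel of $J$, is $\Omega$-flat.

The group $\pi_0^G(c)$ consists of the $p$-local \emph{Brauer relations}, the virtual $G$-sets with zero character. For odd $p$, the Tornehave--Bouc theorem \cite{Bou06}, \cite[Theorem 5.3]{BD15} says that these are generated under induction and inflation by the relations of two groups. These are $C_p\times C_p$ and the Heisenberg group $\mathcal H$ of order $p^3$. So a finite sum of copies of $\B(C_p\times C_p)$ and $\B\mathcal H$ maps to $c$ surjectively on $\upi_0$, and hence on all the groups $[X,-]^G$.

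In particular, finitely many stable maps from $B(C_p\times C_p)_+$ and $B\mathcal H_+$ to the sphere have images that together span the whole $p$-primary cokernel of $J$, in all degrees. Related non-equivariant splittings were found by Priddy \cite{Pri78}.
\end{Example}

\section{Global properties of \texorpdfstring{$\Omega$}{Omega}-flat spectra}\label{sec:properties}

We first show that $\Omega$-flatness is exactly what is needed for the Whitehead conjecture, and that the first step of exactness implies all the others.

\begin{Prop}\label{prop:char}
For a connective global spectrum $E$ the following are equivalent:
\begin{enumerate}[(i)]
\item $E$ is $\Omega$-flat.
\item For every cell structure on $E$ and every finite based orbispace $Y$, the complex $\dots\to P_1^0(Y)\to P_0^0(Y)\to E^0(Y)\to0$ is exact.
\item There is a map $P\to E$ with projective source such that $P^0(Y)\to E^0(Y)$ is surjective for every finite based orbispace $Y$.
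\end{enumerate}
\end{Prop}
\begin{proof}
Theorem \ref{thm:exact} shows that (i) implies (ii), and (ii) clearly implies (iii). Assume (iii). A map from a compact spectrum to $\widetilde\bS[\Om E]$ factors through $\widetilde\bS[Y]$ for some finite based $Y\to\Om E$. Hence it factors through the flat spectrum $\widetilde\bS[\Om P]$. So $\widetilde\bS[\Om E]$ is flat. The complementary summand $\bS[*]$ of $\bS[\Om E]$ is flat by Proposition \ref{prop:kflat}, applied to the zero spectrum.
\end{proof}

These conditions can fail. The Eilenberg--MacLane spectrum of the Burnside ring global functor receives a map from $\bS$ that is bijective on $\upi_0$ and is not an equivalence. By the proof of Theorem \ref{thm:swan}, it is not $\Omega$-flat.

Hausmann observed that the rational chains on subgroup lattices form a projective resolution of the constant global functor \cite[Section 5]{Hau18}. Theorem \ref{thm:exact} gives the integral counterpart: the cellular complex of any cell structure on an $\Omega$-flat spectrum $E$ is a projective resolution of $\upi_0(E)$. Together with \eqref{eq:bredon} this computes the global cohomology of $E$.

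\begin{Cor}
For every $\Omega$-flat spectrum $E$ and every global functor $N$ there are isomorphisms $[E,\Sigma^sHN]\cong\Ext^s_\A(\upi_0(E),N)$.
\end{Cor}

For $E=Sp^\infty$ this says that all global stable cohomology operations out of constant coefficients are Yoneda extensions. The ordinary Steenrod operations reappear when one takes group cohomology as the coefficient functor.

\begin{Prop}
In context (II), the group $\Ext^s_\A(\underline{\Z}_{(p)},H^t(-;\bF_p))$ is isomorphic to the span of those admissible monomials of length $s$ and degree $s+t$ in the mod $p$ Steenrod algebra that do not end in a Bockstein.
\end{Prop}
\begin{proof}
For projective $P$, the group $\Hom(\upi_0(P),H^t(-;\bF_p))$ is the $t$-th mod $p$ cohomology group of the underlying spectrum of $P$. We use the resolution given by the layers $P_s$ of the symmetric product filtration. It computes the $\Ext$ groups as the cohomology of a complex with terms $H^{s+t}(Sp^{p^s}/Sp^{p^{s-1}};\bF_p)$, where $Sp^{p^{-1}}$ means $0$. By Nakaoka \cite{Nak58}, the restrictions $H^*(Sp^\infty;\bF_p)\to H^*(Sp^n;\bF_p)$ are surjective, and the cohomology of the $s$-th layer has the stated basis. The surjectivity implies that all differentials vanish.
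\end{proof}

\end{document}
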